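\documentclass[10pt, a4paper, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Es}{\mathcal{E}}
\newcommand{\Bs}{\mathcal{B}}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\blk}[3]{\begin{pmatrix}#1&#2\\0&#3\end{pmatrix}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
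\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title{Unimodular matrices with reducible characteristic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

\begin{abstract}
For every $n\ge 3$, we prove an asymptotic formula for the number of matrices
in $\SL_n(\ZZ)$ of norm at most $T$ whose characteristic polynomial is
reducible: their proportion is asymptotic to an explicit constant times
$T^{1-n}\log T$. This comes from an equidistribution theorem of Manin type for
the integral points on the variety of unimodular matrices with eigenvalue~$1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Almost all integer polynomials of given degree are irreducible, and the number
of exceptions has been known asymptotically since the work of van der
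Waerden~\cite{vdW} and Chela~\cite{Che}. Much less is known for the
characteristic polynomials of the elements of $\SL_n(\ZZ)$ of norm at most $T$.
Rivin conjectured \cite[Conjecture~8]{Riv06} and then showed~\cite{Riv08} that
the proportion of reducible ones tends to zero. Gorodnik and Nevo~\cite{GN}
proved by the large sieve that even those with Galois group other than $S_n$
have proportion $O(T^{-\delta_n+\eps})$, for an explicit
$\delta_n\le 1/(6n^3-4n)$; for example, $\delta_3=1/150$. For $n=2$, the
reducible matrices are those of trace $\pm2$, and their proportion has order
$1/T$ \cite{Riv12}. For $n\ge3$, the order of magnitude has, to our knowledge,
remained open. Without the condition on the determinant, Rivin conjectured the
order $T^{1-n}\log T$; see \cite[Conjecture~12]{Riv06} and~\cite{AO}.

One may try to treat one polynomial at a time. Eskin, Mozes, and
Shah~\cite{EMS} count the integer matrices with a fixed irreducible
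characteristic polynomial. Habegger, Ostafe, and
Shparlinski~\cite[Conjecture~1.1]{HOS} conjecture the bound
$O(T^{n(n-1)/2+\eps})$, uniformly in the polynomial; see~\cite{BGS,Hab} for
recent progress. Such a bound gives the upper estimate $O(T^{1-n+\eps})$ for
our proportion, but neither its order of magnitude nor an asymptotic formula.
In this paper, we prove the asymptotic formula for all $n\ge3$.

\subsection{The counting problem}

Let $\|\cdot\|$ be the Euclidean norm on $M_n(\RR)=\RR^{n^2}$, let
$\chi_\gamma$ be the characteristic polynomial of $\gamma$, and put
\[
  N_n(T)=\#\{\gamma\in\SL_n(\ZZ) \mid \|\gamma\|\le T,\
  \chi_\gamma\text{ is reducible over }\QQ\}.
\]
We abbreviate $\zeta_n=\zeta(2)\zeta(3)\cdots\zeta(n)$.

\begin{theorem}\label{thm:concrete}
Let $n\ge3$. As $T\to\infty$, we have
\[
  N_n(T)\sim
  \frac{2(n-1)\,\pi^{n^2/2}}
  {\Gamma\bigl(\frac{n-1}2\bigr)\Gamma\bigl(\frac n2\bigr)
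   \Gamma\bigl(\frac{(n-1)^2}2+1\bigr)\,\zeta_n}\;T^{(n-1)^2}\log T .
\]
Equivalently,
\[
  \frac{N_n(T)}{\#\{\gamma\in\SL_n(\ZZ)\mid\|\gamma\|\le T\}}
  \sim C_n\frac{\log T}{T^{n-1}},\qquad
  C_n=\frac{2(n-1)\,\Gamma\bigl(\frac{n(n-1)}2+1\bigr)}
  {\Gamma\bigl(\frac{n-1}2\bigr)\Gamma\bigl(\frac{(n-1)^2}2+1\bigr)}.
\]
The matrices with eigenvalue $1$ and those with eigenvalue $-1$ each account
for half of the main term.
\end{theorem}

For instance, $C_3=12$ and $C_4=2048/(7\pi)$. We do not quantify the error
term, and we do not treat irreducible polynomials with small Galois group.

\subsection{The expected asymptotic formula}

The main task is to count the integral points on
$U=\{\gamma\in\SL_n\mid\det(\gamma-1)=0\}$. This variety is singular, hence not
homogeneous. It is resolved by
\[
  \tU=\{(\gamma,[v])\in\SL_n\times\PP^{n-1}\mid\gamma v=v\},
\]
which has dimension $n^2-2$ and Picard rank $1$. In the framework of
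Chambert-Loir and Tschinkel~\cite{CLT}, one expects the leading constant to
contain the Euler product
\[
  c_{\mathrm{fin}}=\prod_p\Bigl(1-\frac1p\Bigr)\frac{\#\tU(\FF_p)}{p^{n^2-2}}
\]
and a real density at infinity. Here, the rescaled points $\gamma/T$ approach
the cone on which both $\det y$ and $\tr\adj y$ vanish. Let
\[
  \omega=\frac{\mathrm{d}y}{\mathrm{d}(\det y)\wedge\mathrm{d}(\tr\adj y)}
\]
be the Leray measure on the matrices of rank $n-1$ in this cone.

\begin{theorem}\label{thm:abstract}
Let $n\ge3$, $e\in\{\pm1\}$, and $w\in C_c(M_n(\RR))$. As $T\to\infty$,
\[
  \sum_{\substack{\gamma\in\GL_n(\ZZ)\\ \det\gamma=e,\ \det(\gamma-1)=0}}
  w(\gamma/T)
  =\bigl((n-1)\,c_{\mathrm{fin}}\,\omega(w)+o(1)\bigr)\,T^{(n-1)^2}\log T .
\]
\end{theorem}

The factor $(n-1)\log T$ appears because the length of the primitive fixed
vector ranges from $1$ to about $T^{n-1}$.

\subsection{Strategy of the proof}

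As in Katznelson's count of singular matrices~\cite{Kat}, we sort the matrices
by their fixed vector $v$. By transposition, it is enough to treat
$\|v\|\ll T^{(n-1)/2}$. A matrix fixing $v$ is an extension of an automorphism
$g$ of $\ZZ^n/\ZZ v$, and the extensions of a given $g$ form a translate of a
lattice. These lattice points can be counted directly only for
$\|v\|\le T^{(n-1)/n}$, which yields the fraction $2/n$ of the main term. In
the remaining range, most $g$ have no extension of norm at most $T$ at all.

In Section~\ref{sec:lattices}, we let the lattice $\ZZ^n$ vary, and we collect
the results that we quote.

In Section~\ref{sec:uniform}, we prove a uniform bound for unimodular matrices
with given characteristic polynomial, weighted by the Harish-Chandra function
(Proposition~\ref{prop:uniform}). It combines the classical correspondence
between matrices and ideals, Hecke's unfolding of torus periods
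(cf.~\cite{ELMV}), and an average over a unipotent radical as in the trace
formula.

Section~\ref{sec:recurrence} is the core of the proof. The existence of small
extensions is a recurrence problem for $\GL_{n-1}(\ZZ)$ acting on a torus, which
we solve down to the required scale (Proposition~\ref{prop:recurrence}). We pass
to a model over finite fields and combine a count of stabilizer elements with a
spectral gap. This scheme comes from the work of Sarnak and Xue~\cite{SX} and
its applications to optimal lifting~\cite{GK,KL}. On its own, it misses our
range by a power of $T$. We recover the loss by averaging over scalars, which
commute with the action.

In Section~\ref{sec:counting}, we assemble the count. In
Section~\ref{sec:constant}, we compute the constants and deduce both theorems.

\section{Passage to the space of lattices}\label{sec:lattices}

Throughout, $\eps>0$ is arbitrarily small and may change from line to line.
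Implied constants may depend on the dimension, on $\eps$, and on fixed weight
functions. A \emph{compact family} of weights is a bounded equicontinuous family
with supports in a fixed compact set. In this section and the next, $n\ge1$ is
arbitrary.

Let $G_n=\{x\in\GL_n(\RR)\mid\det x=\pm1\}$, and let $X_n=G_n/\GL_n(\ZZ)$ be the
space of lattices of covolume $1$ in $\RR^n$, with its invariant probability
measure. Let $X_n(Z)$ be the compact set of those without nonzero vectors
shorter than $1/Z$. We write $\Aut L=\{\gamma\in G_n\mid\gamma L=L\}$.

Let $n=k+l$ with $k,l\ge1$. A lattice $L\in X_n$ with a primitive sublattice
$L'$ of rank $k$ and covolume $H$ can be written as
\[
  L=r\blk1u1(\Lambda_1\oplus\Lambda_2),\qquad L'=r\Lambda_1,\qquad
  \Lambda_1=H^{1/k}L_1,\qquad\Lambda_2=H^{-1/l}L_2,
\]
where $r\in\mathrm{O}(n)$, $L_1\in X_k$, $L_2\in X_l$, and $u$ lies in the torus
$\Hom(\RR^l,\RR^k)/\Hom(\Lambda_2,\Lambda_1)$. The lattice
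$\Hom(\Lambda_2,\Lambda_1)$ has covolume $H^n$. Siegel's unfolding~\cite{Sie}
and the Iwasawa decomposition give
\begin{equation}\label{eq:unfold}
  \int_{X_n}\sum_{L'}\Phi(L,L')\dd L
  =c_{n,k}\int\Phi(L,L')\,H^{n-1}\dd u\dd L_1\dd L_2\dd H\dd r
\end{equation}
for $\Phi\ge0$, where all measures except $\mathrm{d}H$ have mass $1$. Here,
$c_{n,1}=s_n/\zeta(n)$, where $s_n=\pi^{n/2}/\Gamma(n/2)$ is half the area of
the unit sphere in $\RR^n$. The automorphisms of $L$ that preserve $L'$ are
\begin{equation}\label{eq:aut}
  r\blk{g_1}{b+ug_2-g_1u}{g_2}r^{-1},\qquad
  g_i\in\Aut L_i,\quad b\in\Hom(\Lambda_2,\Lambda_1).
\end{equation}

Let $\Xi$ be the Harish-Chandra function of $\SL_n(\RR)$, extended to $G_n$ by
$\mathrm{O}(n)$-biinvariance. For $Z\ge2$, let $\Xi_Z(x)=\Xi(x)$ if $\|x\|<Z$,
and $\Xi_Z(x)=0$ otherwise. We use the following standard facts; see
\cite[Part~I]{HC} and \cite[Chapters~4 and~7]{Wal}, and~\cite{CHH} for the
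second one.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} We have $\Xi(x)\gg\|x\|^{-n(n-1)/2}$, and
  $\Xi(yxy')\asymp\Xi(x)$ for $y,y'$ in a compact set.
\item\label{H2} If $B\subset\SL_n(\RR)$ is left $\mathrm{SO}(n)$-invariant of
  finite volume, then $\vol(B\cap\sigma B)\le\Xi(\sigma)\vol(B)$.
\item\label{H3} For $g_1\in G_k$ and $g_2\in G_l$, we have
  $\int\Xi_Z\bigl(\begin{smallmatrix}g_1&b\\0&g_2\end{smallmatrix}\bigr)\dd b
  \ll Z^\eps\,\Xi_Z(g_1)\Xi_Z(g_2)$.
\item\label{H4} Let $y\in G_n$ have distinct eigenvalues, and give its
  centralizer $A^\times\cong(\RR^\times)^{r_1}\times(\CC^\times)^{r_2}$ the
  standard Haar measure. Then, uniformly in $y$,
  \[
    |\disc\chi_y|^{1/2}\int_{\GL_n(\RR)/A^\times}\Xi_Z(xyx^{-1})\dd x\ll Z^\eps.
  \]
\end{enumerate}
The last two are usually stated for $\Xi(x)(1+\log\|x\|)^{-a}$ with a large
constant $a$. This function majorizes $\Xi_Z$ up to a factor $O((\log Z)^a)$.

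Now let $m\ge2$, and normalize the Haar measure of $\SL_m(\RR)$ so that
$\SL_m(\ZZ)$ has covolume $1$. By property (T) for $m\ge3$ and Selberg's theorem
for $m=2$, there is $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:mixing}
  \langle\Phi_2,\pi(h)\Phi_1\rangle=\int\Phi_1\int\Phi_2
  +O\bigl(\|h\|^{-\kappa}\mathcal S(\Phi_1)\mathcal S(\Phi_2)\bigr)
\end{equation}
for real smooth compactly supported functions on any congruence quotient of
$\SL_m(\RR)$, uniformly in the quotient; see~\cite[\S2.4]{KM}. Here, the quotient
has measure $1$, $\pi$ is the translation action, and $\mathcal S$ is an
$L^2$-Sobolev norm of fixed order. On $X_m$, this holds for all $h\in G_m$.

Finally, let $\nu_m=\mathrm{d}y/\mathrm{d}(\det y)$ be the Leray measure on the
$m\times m$ matrices of rank $m-1$. By~\cite{DRS,Mau}, for $e=\pm1$ and
$w\in C_c(M_m(\RR))$,
\begin{equation}\label{eq:DRS}
  \sum_{g\in\GL_m(\ZZ),\ \det g=e}w(g/T)
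  =\Bigl(\frac{\nu_m(w)}{\zeta_m}+o(1)\Bigr)T^{m^2-m},
\end{equation}
and $\int_{\SL_m(\RR)}w(h/T)\dd h$ satisfies the same formula. By approximation,
this is uniform for $w$ in a compact family.

\section{Matrices with given characteristic polynomial}\label{sec:uniform}

A \emph{unit polynomial} is a monic $f\in\ZZ[t]$ with $f(0)=\pm1$. All estimates
in this section are uniform in $f$.

\begin{lemma}\label{lem:cyclic}
Let $f$ be a unit polynomial of degree $k$, and let $0<\rho\ll1$. Then
\[
  \int_{X_k}\sum_{\gamma,v}\Xi_Z(\gamma)\dd L\ll\rho^kZ^\eps,
\]
where the sum runs over $\gamma\in\Aut L$ with $\chi_\gamma=f$ and over $v\in L$
with $\|v\|\le\rho$ such that $v,\gamma v,\dots,\gamma^{k-1}v$ are linearly
independent.
\end{lemma}

\begin{proof}
Put $R=\ZZ[t]/(f)$. The group $\GL_k(\ZZ)$ acts freely on the pairs
$(\gamma,v)\in\GL_k(\ZZ)\times\ZZ^k$ with $\chi_\gamma=f$ and $v$ cyclic over
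$\QQ$. Pulling back $\ZZ^k$ along $P\mapsto P(\gamma)v$ identifies the orbits
with the $R$-modules $I\subset R\otimes\QQ$ that contain $R$ with finite index
$N_I$. The matrix $K=(v,\dots,\gamma^{k-1}v)$ satisfies $|\det K|=N_I$,
$v=Ke_1$, and $\gamma=KCK^{-1}$, where $C$ is the companion matrix of $f$.
Hence, our integral is a constant multiple of $\sum_IJ(\rho N_I^{-1/k})$, where
\[
  J(s)=\int_{y\in G_k,\ \|ye_1\|\le s}\Xi_Z(yCy^{-1})\dd y.
\]
By Hadamard's inequality, only $N_I\ll Z^{k^2}$ contribute.

We claim that $J(s)\ll s^kZ^\eps$ for every real monic $f$ with $f(0)=\pm1$.
As $\Xi_Z$ is lower semicontinuous, Fatou's lemma allows us to assume that $f$
is separable. Since $J$ is increasing,
\[
  s^{-k}J(s)\ll\int_0^\infty J(s')\frac{\mathrm{d}s'}{s'^{\,k+1}}
  \ll\int_{y\in\GL_k(\RR),\ \|ye_1\|\le1}\Xi_Z(yCy^{-1})\,|\det y|\dd^\times y.
\]
We integrate first over the centralizer $A^\times$ of $C$, where
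$A=\RR[t]/(f)$. The measure $|\det a|\dd^\times a$ is the standard additive
measure of $A$. Up to a constant, it is $|\disc f|^{1/2}$ times the Lebesgue
measure in the coordinates $ae_1\in\RR^k$. Therefore,
\[
  \int_{a\in A^\times,\ \|yae_1\|\le1}|\det ya|\dd^\times a\ll|\disc f|^{1/2},
\]
and the claim follows from~\ref{H4}.

It remains to show that $\sum_IN_I^{-1-\eps}\ll1$. The pairing that sends
$(a,b)$ to the coefficient of $t^{k-1}$ in $ab$ is unimodular on $R$. Taking
duals therefore maps the modules $I$ injectively to ideals of $R$ of index
$N_I$. By Lustig's formula (\cite{Lus}, see also \cite[Example~4.3]{Lyn}), the
ideal zeta function of a two-dimensional regular local ring with residue field
$\FF_q$ is $\prod_{j\ge1}(1-q^{j-1-js})^{-1}$. Every local ring of $R$ at a
maximal ideal is a quotient of such a ring, and at most $k$ maximal ideals lie
above each prime. Thus, our sum is at most
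$\prod_{j\ge1}\zeta(1+j\eps)^k<\infty$.
\end{proof}

\begin{prop}\label{prop:uniform}
For every unit polynomial $f$ of degree $n$, we have
\[
  \int_{X_n(Z)}\sum_{\substack{\gamma\in\Aut L\\\chi_\gamma=f}}\Xi_Z(\gamma)\dd L
  \ll Z^\eps\qquad\text{and}\qquad
  \sum_{\substack{\gamma\in\GL_n(\ZZ)\\\chi_\gamma=f}}\Xi_Z(\gamma)\ll Z^\eps .
\]
\end{prop}

\begin{proof}
The second bound follows from the first one for $2Z$, by restricting to a
neighborhood of $\ZZ^n$ and using~\ref{H1}. We prove the first by induction
on~$n$.

Let $v$ be a shortest nonzero vector of $L$, and put $L'=L\cap\QQ[\gamma]v$. At
the cost of a factor $O(\log Z)$, we may fix $\rho$ with $\rho\le\|v\|\le2\rho$
and $1/Z\le\rho\ll1$, the rank $k$ of $L'$, and the characteristic polynomial
$f_1$ of $\gamma$ on $L'$. If $k=n$, we apply Lemma~\ref{lem:cyclic}.

Let $k<n$, and use~\eqref{eq:unfold} and~\eqref{eq:aut}. We have
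$H\ll Z^{n^2}$. Minkowski's theorem, applied to sublattices of $L$ containing
$L'$, shows:
\begin{equation}\label{eq:minkowski}
  \text{for $0\le j\le l$, all rank $j$ sublattices of $\Lambda_2$ have covolume
  $\gg\rho^{k+j}/H$.}
\end{equation}
In particular, $H\gg\rho^k$ and $L_2\in X_l(Z^{O(1)})$. Considering successive
minima, we also see that $\Lambda_2$ has $O(\lambda^lH\rho^{-k})$ vectors of
length at most $2\lambda\rho$, for every $\lambda\ge1$. We
keep~\eqref{eq:minkowski} and forget that $v$ is shortest, so that $u$ is
unrestricted.

Fix $g_1$, $g_2$, and the cyclic vector $v\in\Lambda_1$ of $g_1$. Put
$F_Z(\beta)=\Xi_Z\bigl(\begin{smallmatrix}g_1&\beta g_2\\0&g_2\end{smallmatrix}\bigr)$.
After replacing $b$ by $bg_2$, we must estimate
\[
  S=\int\sum_{b\in\Hom(\Lambda_2,\Lambda_1)}F_Z(b+u-g_1ug_2^{-1})\dd u.
\]
By~\ref{H1}, $F_Z\ll F_{2Z}*e^{-\pi\|\cdot\|^2}$. We apply Poisson summation to
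the Gaussian. The dual lattice for the trace pairing is
$\Hom(\Lambda_1,\Lambda_2)$, and the average over $u$ leaves only the
frequencies $\psi$ with $\psi g_1=g_2\psi$. Hence,
\[
  S\ll H^{-n}\int F_{2Z}(\beta)\dd\beta
  \sum_{\psi g_1=g_2\psi}e^{-\pi\|\psi\|^2}.
\]
Such a $\psi$ is determined by $\psi v\in\Lambda_2$, and
$\|\psi v\|\le2\rho\|\psi\|$. The last sum is therefore $O(H\rho^{-k})$,
and~\ref{H3} gives
\[
  S\ll Z^\eps H^{1-n}\rho^{-k}\,\Xi_{2Z}(g_1)\,\Xi_{2Z}(g_2).
\]
By Lemma~\ref{lem:cyclic} with radius $2\rho H^{-1/k}$, summing $\Xi_{2Z}(g_1)$
over $(g_1,v)$ and integrating over $L_1$ gives $O(\rho^kH^{-1}Z^\eps)$. By
induction, summing $\Xi_{2Z}(g_2)$ over $g_2$ with $\chi_{g_2}=f/f_1$ and
integrating over $L_2$ gives $O(Z^\eps)$. We are left with
$Z^\eps\int\mathrm{d}H/H$ over a range $|\log H|\ll\log Z$.
\end{proof}

There are $O(T^{n(n-1)/2})$ unit polynomials of degree $n$ whose roots are
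$O(T)$. By Proposition~\ref{prop:uniform} and~\ref{H1}, any set $\mathcal F$ of
unit polynomials of degree $n$ satisfies
\begin{equation}\label{eq:discard}
  \#\{\gamma\in\GL_n(\ZZ)\mid\|\gamma\|\ll T,\ \chi_\gamma\in\mathcal F\}
  \ll\#\mathcal F\cdot T^{n(n-1)/2+\eps}.
\end{equation}
We also need a bound without the factor $T^\eps$ for lattices in the cusp.

\begin{lemma}\label{lem:cusp}
Let $m\ge2$, and let $X\subset X_m(T^{O(1)})$ be measurable. Then
\[
  \int_X\#\{g\in\Aut L\mid\|g\|\le T\}\dd L
  \ll\bigl(\vol(X)+T^{-\kappa/2}\bigr)T^{m^2-m}.
\]
\end{lemma}

\begin{proof}
Call the integrand $N(L,T)$. Fix a smooth bump function $\alpha\ge0$ at the
identity of $G_m$, and put $\Phi_L(L')=\sum_{yL=L'}\alpha(y)$ for $L'\in X_m$.
For a suitable constant $C$, unfolding shows that $\int\Phi_L\ll1$, that
$\mathcal S(\Phi_L)^2\ll N(L,C)$, and that
\[
  N(L,T)\ll\int_{\|h\|\le CT}\langle\Phi_L,\pi(h)\Phi_L\rangle\dd h .
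\]
By~\eqref{eq:mixing}, this is $\ll T^{m^2-m}(1+T^{-\kappa}N(L,C))$. Only $O(1)$
characteristic polynomials occur in $N(L,C)$, so its integral over $X$ is
$O(T^\eps)$ by Proposition~\ref{prop:uniform}.
\end{proof}

\section{Recurrence on tori}\label{sec:recurrence}

Fix $m\ge2$, $e\in\{\pm1\}$, and $0<\eta<1/4$. In this section, vectors are
rows, and $\xi$ runs through $[0,1)^m$, which we identify with $\RR^m/\ZZ^m$.
If $g\in\GL_m(\ZZ)$ satisfies $\det(g-1)\ne0$, then
\begin{equation}\label{eq:mean}
  \int\sum_{b\in b_0+\ZZ^m(g-1)}F\bigl(b+\xi(g-1)\bigr)\dd\xi
  =\frac1{|\det(g-1)|}\int_{\RR^m}F
\end{equation}
for $F\in L^1(\RR^m)$ and $b_0\in\ZZ^m$. In particular, the sum over all
$b\in\ZZ^m$ has mean $\int F$. We show that after summing over $g$, it is close
to its mean for most $\xi$.

\begin{prop}\label{prop:recurrence}
For $W\in C_c(M_m(\RR)\times\RR^m)$ and $\Delta\ge T^{-(m-1)/2+2\eta}$, put
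\[
  S(\xi)=\sum_{\substack{g\in\GL_m(\ZZ)\\\det g=e,\ \det(g-1)\ne0}}\
  \sum_{b\in\ZZ^m}W\Bigl(\frac gT,\frac{b+\xi(g-1)}\Delta\Bigr).
\]
As $T\to\infty$, uniformly in $\Delta$ and for $W$ in a compact family,
\[
  \int\Bigl|\frac{S(\xi)}{\Delta^mT^{m^2-m}}
  -\frac1{\zeta_m}\iint W(z,\beta)\dd\beta\dd\nu_m(z)\Bigr|\dd\xi\to0.
\]
\end{prop}

We shall use the parameters
\begin{gather*}
  \delta=T^{-(m-1)/2+\eta},\qquad Q=T^{(m-\eta)/2},\qquad
  R=\delta Q=T^{(1+\eta)/2},\\
  T_1=T^{\frac{m-2}{2(m-1)}},\qquad T_2=\frac{Q^{1/(m-1)}}{\log T},\qquad
  T_0=\frac T{T_1T_2}\ge T^{\frac\eta{2(m-1)}}.
\end{gather*}
Let $\EE_q$ be the average over the primes $q\in(Q,2Q]$, and let $\EE_p$ and
$\EE_v$ be averages over $S_q=\FF_q^m\setminus\{0\}$. For $i=1,2$, let $\Bs_i$
be the set of $\sigma\in\SL_m(\ZZ)$ all of whose minors have absolute value at
most $T_i^m\log T$. For $F\colon S_q\to\RR_{\ge0}$, put $\overline F=\EE_vF(v)$
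and
\[
  \Es_i(F)=T_i^{-m(m-1)}\sum_{\sigma\in\Bs_i}\Xi(\sigma)\,\EE_vF(v)F(v\sigma).
\]

\begin{lemma}\label{lem:mixing}
Let $w\in C_c(M_m(\RR))$ be nonnegative and supported on matrices of rank at
least $m-1$, and let $\tau>0$. For $T$ large in terms of $w$ and $\tau$, all
$q$, and all $F_1,F_2\colon S_q\to\RR_{\ge0}$, we have
\begin{multline*}
  T^{m-m^2}\sum_{g\in\SL_m(\ZZ)}w(g/T)
  \bigl(\EE_vF_2(v)F_1(vg)-\overline{F}_1\overline{F}_2\bigr)\\
  =O\bigl(\tau\overline{F}_1\overline{F}_2\bigr)
  +O_\tau\bigl(T_0^{-\kappa}\Es_1(F_1)^{1/2}\Es_2(F_2)^{1/2}\bigr).
\end{multline*}
\end{lemma}

\begin{proof}
Consider the quotient of $S_q\times\SL_m(\RR)$ by $(v,gx)\sim(vg,x)$ for
$g\in\SL_m(\ZZ)$. Since $\SL_m(\ZZ)$ is transitive on $S_q$, this is a
congruence quotient of $\SL_m(\RR)$, which acts by right translation. For
$\alpha\in C_c(\SL_m(\RR))$, the function
$P_\alpha F(v,x)=\sum_gF(vg)\alpha(g^{-1}x)$ on it has mean
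$\overline F\int\alpha$, and
\begin{equation}\label{eq:poincare}
  \langle P_{\alpha_2}F_2,\pi(h)P_{\alpha_1}F_1\rangle
  =\sum_g\EE_vF_2(v)F_1(vg)\int\alpha_2(x)\alpha_1(g^{-1}xh)\dd x.
\end{equation}

Choose weights $w^\pm$ of the same kind as $w$ with $\nu_m(w^+-w^-)\le\tau$ and
with $w^-(x^{-1}zy)\le w(z)\le w^+(x^{-1}zy)$ for all $x,y$ near the identity.
Take $\alpha_1,\alpha_2\ge0$ of integral $1$, supported that near. The integrals
of~\eqref{eq:poincare} against $w^\pm(h/T)\dd h$ then enclose
$\sum_gw(g/T)\EE_vF_2(v)F_1(vg)$. By~\eqref{eq:DRS}, it suffices to show
that~\eqref{eq:poincare} equals $\overline{F}_1\overline{F}_2$ up to the stated
error whenever $w^+(h/T)\ne0$. Such an $h$ has the form $h_1a(T)h_2$, with
$h_1,h_2$ in a compact set and
\[
  a(T)=\operatorname{diag}(T,\dots,T,T^{1-m}).
\]
Absorbing $h_1$ and $h_2$, we may assume that $h=a(T)$, with $\alpha_1,\alpha_2$
in a compact family.

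Write $a_i=a(T_i)$. An element $u$ near the identity factors as $u^-u^+$, where
$u^-$ is block lower unipotent, $u^+$ is block upper triangular, and both are
near the identity. For $V\ge1$, the elements $a(V)u^-a(V)^{-1}$ and
$a(V)^{-1}u^+a(V)$ stay near the identity. Applying this twice gives a form of
the wavefront lemma of~\cite{EM}: for every compact symmetric neighborhood $\Os$
of the identity, there is a smooth bump function $\phi\ge0$ of integral $1$ such
that
\[
  a_2ua_0u'a_1\in\Os\,a(T)\,\Os\qquad\text{for all $u,u'$ in the support of $\phi$.}
\]
Let $\alpha_i^+(x)$ and $\alpha_i^-(x)$ be the maximum and the minimum of
$\alpha_i$ on $x\Os$, and choose $\Os$ so that
$\int(\alpha_i^+-\alpha_i^-)\le\tau$. By positivity, \eqref{eq:poincare} lies
between the two numbers
$\langle P_{\alpha_2^\pm}F_2,\pi(a_2ua_0u'a_1)P_{\alpha_1^\pm}F_1\rangle$.
Averaging over $u$ and $u'$ turns these into
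$\langle P_{\theta_2}F_2,\pi(a_0)P_{\theta_1}F_1\rangle$, where
\[
  \theta_1(x)=\int\phi(u)\alpha_1^\pm(xua_1)\dd u,\qquad
  \theta_2(x)=\int\phi(u)\alpha_2^\pm(xu^{-1}a_2^{-1})\dd u.
\]
We have $\int\theta_i=1+O(\tau)$. By~\eqref{eq:mixing}, it remains to prove that
$\mathcal S(P_{\theta_i}F_i)^2\ll_\tau\Es_i(F_i)$.

For a fixed compact $\mathrm{SO}(m)$-biinvariant set $\Omega$, the functions
$\theta_1,\theta_2$ are supported on $B_1=\Omega a_1^{-1}\Omega$ and
$B_2=\Omega a_2\Omega$, and $\vol(B_i)\ll T_i^{m(m-1)}$. If $u$ and $u_0$ both
contribute to $\theta_1(x)$, then $u_0^{-1}u$ and $a_1^{-1}u_0^{-1}ua_1$ are
bounded, so $m-1$ entries of $u_0^{-1}u$ are $O(T_1^{-m})$. The contributing $u$
thus have measure $O(T_1^{-m(m-1)})$, and similarly for $\theta_2$. Derivatives
along right translations can be moved onto $\phi$. Hence, $\theta_i$ and these
derivatives are $\ll_\tau T_i^{-m(m-1)}1_{B_i}$. Now~\eqref{eq:poincare} with
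$h=1$ and~\ref{H2} give
\[
  \mathcal S(P_{\theta_i}F_i)^2\ll_\tau T_i^{-m(m-1)}
  \sum_{\sigma\in\SL_m(\ZZ)\cap B_iB_i^{-1}}\Xi(\sigma)\,\EE_vF_i(v)F_i(v\sigma).
\]
For these $\sigma$ and $1\le j<m$, we have
$\|{\wedge^j}\sigma\|\ll\|{\wedge^j}a_i\|\,\|{\wedge^j}a_i^{-1}\|\ll T_i^jT_i^{m-j}$.
So they lie in $\Bs_i$ for large $T$.
\end{proof}

Let $J\subset\RR^m/\ZZ^m$ be a cube of side $\asymp\delta$, in any position, and
put $J_q=\{k\in\FF_q^m\mid k/q\in J\}$. This is a box with sides $\asymp R$. Let
$A_q\subset S_q$ be arbitrary subsets. For $p\in S_q$, define
\[
  D_p=\#S_q\cdot1_{\{p\}},\qquad
  F_p(v)=\#S_q\cdot\Prob\bigl(\mu^{-1}p\in A_q\text{ and }p+\mu k=v\bigr),
\]
where $\mu\in\FF_q^\times$ and $k\in J_q$ are uniform and independent. The
average over $\mu$ spreads the target $p+J_q$ over a cone with vertex $p$.

\begin{lemma}\label{lem:energy}
We have $\EE_q\EE_p\Es_2(D_p)\ll T^\eps$ and $\EE_q\EE_p\Es_1(F_p)\ll T^\eps$,
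uniformly in $J$ and the sets $A_q$.
\end{lemma}

\begin{proof}
For $\sigma\in\Bs_i$, let $d$ and $d_q$ be the coranks of $\sigma-1$ over $\QQ$
and over $\FF_q$. Suppose that $d<m$. Then $\chi_\sigma/(t-1)^d$ is a unit
polynomial of degree $m-d$ with coefficients $O(T_i^m\log T)$. There are
$O(T_i^{m(m-d-1)}T^\eps)$ of these, so Proposition~\ref{prop:uniform} gives
\begin{equation}\label{eq:mass}
  T_i^{-m(m-1)}\sum_{\sigma\in\Bs_i\text{ of corank }d}\Xi(\sigma)
  \ll T_i^{-md}T^\eps\qquad(0\le d<m).
\end{equation}
A nonzero minor of $\sigma-1$ of size $m-d$ is divisible by
$\prod_qq^{d_q-d}$, and it is $O(T_i^m\log T)=o(Q^2)$. Hence,
$\sum_q(d_q-d)\le1$, and
\begin{equation}\label{eq:jump}
  \EE_q\,q^{d_q}\ll Q^d\log T.
\end{equation}

We have $\EE_p\EE_vD_p(v)D_p(v\sigma)=q^{d_q}-1$. Adding the term $\sigma=1$, we
find
\[
  \EE_q\EE_p\Es_2(D_p)\ll T^\eps\sum_{d<m}(QT_2^{-m})^d+Q^mT_2^{-m(m-1)}\ll T^\eps .
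\]

For $F_p$, let $(\mu',k')$ be an independent copy of $(\mu,k)$. The equation
$(p+\mu k)\sigma=p+\mu'k'$ can be written as
$(p+\mu k)(\sigma-1)=\mu'k'-\mu k$. Counting its solutions $p$, we obtain
\begin{equation}\label{eq:collision}
  \EE_p\EE_vF_p(v)F_p(v\sigma)
  \le q^{d_q}\Prob\bigl(\mu'k'-\mu k\in\FF_q^m(\sigma-1)\bigr).
\end{equation}
By~\eqref{eq:mass} and~\eqref{eq:jump}, the terms with $d=0$ contribute
$O(T^\eps)$.

Let $1\le d<m$, and choose a subspace $V\supset\FF_q^m(\sigma-1)$ of codimension
$d$. Note that $k$ lies in a given subspace of codimension $j$ with probability
$O(R^{-j})$. Suppose that $\mu'k'-\mu k\in V$. If $k'\in V$, then $k\in V$.
Otherwise, $k\in(V+\FF_qk')\setminus V$, and $\mu$ is determined by
$k,k',\mu'$. So the probability in~\eqref{eq:collision} is
$\ll R^{-2d}+Q^{-1}R^{1-d}$. Since $Q\le T^{m/2}$ and $R\ge T^{1/2}$, these
terms contribute
\[
  \ll T^\eps T_1^{-md}\bigl((Q/R^2)^d+(Q/R)^{d-1}\bigr)
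  \le T^\eps T_1^{-md}\bigl(T^{d(m-2)/2}+T^{(d-1)(m-1)/2}\bigr).
\]
This is $O(T^\eps)$, because $T_1^m\ge T^{(m-2)/2}$ and $(d-1)(m-1)\le d(m-2)$.

Finally, let $\sigma=1$. We count the linearly dependent pairs $k,k'\in J_q$,
lifting $J_q$ to a box in $\ZZ^m$. There are $O(R^m)$ pairs with $k=k'$.
Otherwise, $k'-k=jz$ with $z\in\ZZ^m$ primitive and $0<j\ll R/\|z\|$, and
$k\in\ZZ z+q\ZZ^m$. Pick a coordinate $z_a\ne0$. For a vector $x$ of length
$O(R)$ in this lattice, the $m-1$ integers $z_ax_b-z_bx_a$ with $b\ne a$ are
multiples of $q$ of size $O(R^2)$, and they determine $x$ modulo $\ZZ z$. Thus,
there are $\ll(R/\|z\|)(1+R^2/Q)^{m-1}$ choices for $k$. Summing over $j$ and
$z$, we get $\ll R^m(1+R^2/Q)^{m-1}\log T$ pairs. Unless $k=k'=0$, the equation
$\mu k=\mu'k'$ determines $\mu$ in terms of the other variables. Therefore,
\[
  q^m\Prob(\mu k=\mu'k')\ll(Q/R^2)^m+\bigl(Q^{m-1}R^{-m}+R^{m-2}\bigr)\log T
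  \ll T^{m(m-2)/2}\log T.
\]
As $T^{m(m-2)/2}=T_1^{m(m-1)}$, this term also contributes $O(T^\eps)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:recurrence}]
Let $w$ be as in Lemma~\ref{lem:mixing}. With $g$ running through the elements
of $\GL_m(\ZZ)$ of determinant $e$, put
\[
  M=\sum_gw(g/T),\qquad N_J(\xi)=\sum_gw(g/T)1_J\bigl(\xi(g-1)\bigr),\qquad
  Y=\delta^mT^{m^2-m}.
\]

We start with rational points. Let $\iota=\operatorname{diag}(1,\dots,1,e)$. We
apply Lemma~\ref{lem:mixing} to the weight $z\mapsto w(z\iota)$, with $F_2=D_p$
and $F_1(v)=F_p(v\iota)$. Note that $\Es_1(F_1)=\Es_1(F_p)$,
$\overline{D}_p=1$, and $\overline{F}_p\le1$. Since $T_0$ is at least a fixed
power of $T$, Lemma~\ref{lem:energy} and the Cauchy--Schwarz inequality give
\[
  \EE_q\EE_p\Bigl(\sum_gw(g/T)F_p(pg)-M\overline{F}_p\Bigr)=o(T^{m^2-m}).
\]
The condition $p+\mu k=pg$ means that $k=\mu^{-1}p(g-1)$, and $\mu^{-1}p$ is
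uniform in $S_q$. Consequently,
\[
  \EE_p\sum_gw(g/T)F_p(pg)=\frac{\#S_q}{\#J_q}\,\EE_p1_{A_q}(p)N_J(p/q),\qquad
  \EE_p\overline{F}_p=\EE_p1_{A_q}(p)+O(Q^{-m}).
\]
Moreover, $\#J_q/\#S_q\sim\vol(J)$. Taking for $A_q$ first the set where
$N_J(p/q)>\vol(J)M$ and then its complement, we conclude that
\begin{equation}\label{eq:finite}
  \EE_q\EE_p\bigl|N_J(p/q)-\vol(J)M\bigr|=o(Y).
\end{equation}

Next, we pass to the Lebesgue measure. Let $I$ be a cube of side $\delta$, let
$J^\pm$ be the concentric cubes of sides $\delta(1\pm(\log T)^{-1/2})$, and put
$\rho=\delta/(T\log T)$. If $\xi$ is within $\rho$ of $p/q$ on the torus, then
$N_{J^-}(p/q)\le N_I(\xi)\le N_{J^+}(p/q)$. Fix a smooth probability density
$\phi$ supported in the unit ball, and let $\Psi$ be the density on the torus of
$p/q+\rho x$, where $x$ has density $\phi$. By~\eqref{eq:finite}, we have
$\int\Psi\,|N_I-\delta^mM|=o(Y)$. The Fourier coefficient of $\Psi$ at
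$j\in\ZZ^m$ is
$\widehat\phi(\rho j)\,\EE_q(q^m1_{q\mid j}-1)/(q^m-1)$, and the sum of
$|\widehat\phi(\rho j)|^2$ over the nonzero $j\in a\ZZ^m$ is $O((\rho a)^{-m})$
for every $a\ge1$. Expanding the square, we find
\[
  \|\Psi-1\|_2^2\ll\rho^{-m}\bigl(Q^{-2m}+Q^{-m-1}\log T\bigr)
  \ll T^{-(m-1)\eta/2+\eps}.
\]
Since the positive part $(\delta^mM-N_I)^+$ is $O(Y)$ everywhere, it follows
that its integral over the torus is $o(Y)$.

Let $M^\circ$ and $N_I^\circ$ be the parts of $M$ and $N_I$ with
$\det(g-1)\ne0$. If $g-1$ has corank $d\ge1$, then $\chi_g$ is one of
$O(T^{(m-d)(m-d-1)/2})$ polynomials. By~\eqref{eq:discard}, there are
$O(T^{m^2-m-d(m-1)/2+\eps})$ such $g$. For each of them, $\xi(g-1)\in I$ holds
on a set of measure at most $\delta^{m-d}$. Hence, $M-M^\circ=o(T^{m^2-m})$ and
$\int(N_I-N_I^\circ)\ll YT^{-\eta+\eps}$. As $N_I^\circ$ has mean
$\delta^mM^\circ$ by~\eqref{eq:mean}, we get
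\begin{equation}\label{eq:cube}
  \int|N_I^\circ-\delta^mM^\circ|=2\int(\delta^mM^\circ-N_I^\circ)^+=o(Y),
\end{equation}
uniformly in $I$. For an arbitrary $w\in C_c(M_m(\RR))$, the left-hand side is
$\ll(\nu_m(|w|)+o(1))Y$ by~\eqref{eq:mean} and~\eqref{eq:DRS}. By approximation,
\eqref{eq:cube} thus holds for all $w$, uniformly in compact families.

Finally, tile $\RR^m$ by cubes $I$ of side $\delta$ with centers $\beta_I$, and
replace $W(z,\beta/\Delta)$ by $W(z,\beta_I/\Delta)$ for $\beta\in I$. Since
$\delta/\Delta\to0$, this changes $S$ by $o(\Delta^mT^{m^2-m})$ in $L^1$,
by~\eqref{eq:mean}. We apply~\eqref{eq:cube} and~\eqref{eq:DRS} to each of the
$O((\Delta/\delta)^m)$ relevant cubes. The main terms form a Riemann sum for the
asserted integral.
\end{proof}

\section{Counting}\label{sec:counting}

From now on, $n\ge3$ and $m=n-1$, and we keep $e$ and $\eta$. Define
\[
  \omega_r(w)=\iint w\Bigl(r\blk0\beta zr^{-1}\Bigr)\dd\beta\dd\nu_m(z),\qquad
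  \omega'(w)=s_n\int_{\mathrm{O}(n)}\omega_r(w)\dd r .
\]
The matrices of rank less than $m$ form a null set for $\omega'$.

Call a unit polynomial $f$ of degree $m$ \emph{good} if $f(1)\ne0$ and the
squarefull part of $f(1)$ is at most $T^\eta$. Among the unit polynomials with
roots $O(T)$,
\begin{equation}\label{eq:bad}
  \text{only $O(T^{m(m-1)/2-\eta/2})$ are not good.}
\end{equation}
Indeed, once the other coefficients are fixed, that of $t$ is determined by
$f(1)=O(T^{m-1})$, and $O(T^{m-1-\eta/2})$ values of $f(1)$ are excluded.

For $L\in X_n$, call $\gamma\in\Aut L$ \emph{good} if $\det\gamma=e$ and
$\chi_\gamma=(t-1)f$ with $f$ good. Then $\gamma$ fixes a primitive vector of
$L$, unique up to sign, whose length we denote by $H(\gamma)$. Let $\ct(\gamma)$
be the greatest common divisor of the $m\times m$ minors of $\gamma-1$ in a
basis of $L$.

\begin{lemma}\label{lem:average}
Let $\psi\ge0$ be continuous on $X_n$, supported in $X_n(2)$, and of integral
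$1$. For nonnegative $w\in C_c(M_n(\RR))$, put
\[
  K(A,B)=\int_{X_n}\psi(L)
  \sum_{\substack{\gamma\in\Aut L\text{ good}\\A\le H(\gamma)\le B}}w(\gamma/T)\dd L.
\]
\begin{enumerate}[label=(\roman*)]
\item For $1/2\le A\le B\le T^n$, we have $K(A,B)\ll T^{m^2}\log(B/A)$, with an
  implied constant that does not depend on $\eta$.
\item For $B\asymp T^{m/2-2\eta}$, we have
  $K(1/2,B)=(\omega'(w)/\zeta_n+o(1))\,T^{m^2}\log B$.
\item The $\gamma$ with $\ct(\gamma)>T^{3\eta}$ contribute $o(T^{m^2}\log T)$ to
  $K(1/2,T^n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use~\eqref{eq:unfold} and~\eqref{eq:aut} with $k=1$ and $g_1=1$. Write
$L_2=x\ZZ^m$, $g_2=xgx^{-1}$, and $u=H^{n/m}\xi x^{-1}$. The elements of
$\Hom(\Lambda_2,\Lambda_1)$ are $H^{n/m}bx^{-1}$ with $b\in\ZZ^m$. This gives
\begin{equation}\label{eq:K}
  K(A,B)=\frac{s_n}{\zeta(n)}\int_{\mathrm{O}(n)}\int_A^B\int_{X_m}\int
  \psi(L)\,S^*(\xi)\dd\xi\dd L_2\,H^{n-1}\dd H\dd r .
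\end{equation}
Here, $S^*$ is the part with $\chi_g$ good of the sum $S$ in
Proposition~\ref{prop:recurrence}, for
\[
  \Delta=TH^{-n/m},\qquad
  W(z,\beta)=w\Bigl(r\blk{1/T}{\beta x^{-1}}{xzx^{-1}}r^{-1}\Bigr).
\]
If $\psi(L)\ne0$, then the nonzero vectors of $\Lambda_2$ have length $\gg1/H$,
so $L_2\in X_m(T^{O(1)})$. By~\eqref{eq:mean},
\[
  \int S^*(\xi)\dd\xi\ll T^mH^{-n}\,\#\{g_2\in\Aut L_2\mid\|g_2\|\ll T\}.
\]
Lemma~\ref{lem:cusp} now yields (i). It also shows that the $L_2$ outside a
fixed $X_m(Z)$ contribute $\ll(1-\vol X_m(Z)+o(1))T^{m^2}\log T$.

For (ii), we may therefore restrict to $L_2\in X_m(Z)$ and let $Z\to\infty$ at
the end. Then $x$ can be taken in a compact set, so $W$ lies in a compact
family. By~\eqref{eq:discard}, \eqref{eq:bad}, and~\eqref{eq:mean}, we have
$\int(S-S^*)=o(\Delta^mT^{m^2-m})$. For $H\le B$ and large $T$, we have
$\Delta\ge T^{-(m-1)/2+2\eta}$. Since $\nu_m$ is invariant under conjugation,
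Proposition~\ref{prop:recurrence} shows that
\[
  \int\Bigl|S^*(\xi)-\frac{\omega_r(w)}{\zeta_m}T^{m^2}H^{-n}\Bigr|\dd\xi
  =o(T^{m^2}H^{-n}),
\]
uniformly in $r$, $H$, and $L_2$. As $\psi$ is bounded, we may replace $S^*$ by
this constant in~\eqref{eq:K}. By the equidistribution of expanding
horospheres~\cite[\S2.2]{KM}, $\int\psi(L)\dd\xi\to1$ as $H\to\infty$, for all
$r$ and $L_2$. Dominated convergence gives~(ii).

For (iii), fix $g$ with $\chi_g$ good. The group $\mathcal G=\ZZ^m/\ZZ^m(g-1)$
has order $D=|\chi_g(1)|$. Let $D'$ be its exponent. If a prime divides $D/D'$,
then its square divides $D$, so $D/D'\le T^\eta$. In a suitable basis of $L$, we
have $\gamma=\bigl(\begin{smallmatrix}1&b\\0&g\end{smallmatrix}\bigr)$, whence
$\ct(\gamma)=\#(\mathcal G/\langle b\rangle)$. If this exceeds $T^{3\eta}$, then
$b$ has order $D'/a$ in $\mathcal G$ for a divisor $a>T^{2\eta}$ of $D'$. The
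elements killed by $D'/a$ form a subgroup of index at least $a$. By the divisor
bound, the classes $b$ in question have proportion $O(T^{-2\eta+\eps})$.
By~\eqref{eq:mean}, the proof of (i) gains this factor.
\end{proof}

\begin{prop}\label{prop:count}
Let $w^{\mathsf T}(y)=w(y^{\mathsf T})$. The sum in Theorem~\ref{thm:abstract}
is
\[
  \Bigl(\frac m{2\zeta_n}\bigl(\omega'(w)+\omega'(w^{\mathsf T})\bigr)+o(1)\Bigr)
  T^{m^2}\log T.
\]
\end{prop}

\begin{proof}
We may assume that $w\ge0$. By~\eqref{eq:discard} and~\eqref{eq:bad}, the
matrices that are not good contribute $O(T^{m^2-\eta/2+\eps})$.

For $x$ near the identity, conjugation by $x$ maps the good elements of
$\GL_n(\ZZ)$ bijectively to those of $\Aut(x\ZZ^n)$. It preserves $\ct$ and
changes $H$ by a factor of at most $2$. We take $\psi$ supported near $\ZZ^n$
and enclose $w$ between weights $w^\pm$ with $\omega'(w^+-w^-)$ arbitrarily
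small. This shows that Lemma~\ref{lem:average} also holds for the single lattice
$\ZZ^n$, as long as $H(\gamma)\le T^m$, and with $1+\log(B/A)$ in~(i).

Put $B=T^{m/2-2\eta}$. If $v$ and $v'$ are the primitive fixed vectors of a good
$\gamma\in\GL_n(\ZZ)$ and of its transpose, then
$\adj(\gamma-1)=\pm\ct(\gamma)\,v\,v'^{\mathsf T}$. Hence,
\begin{equation}\label{eq:adjugate}
  \ct(\gamma)\,H(\gamma)\,H(\gamma^{\mathsf T})=\|\adj(\gamma-1)\|\ll T^m.
\end{equation}
So one of $H(\gamma)$ and $H(\gamma^{\mathsf T})$ is $O(T^{m/2})$. We apply (ii)
up to $B$ and (i) beyond $B$, both to $w$ and to $w^{\mathsf T}$. This gives the
asserted upper bound, up to $O(\eta T^{m^2}\log T)$.

For the lower bound, we may assume that $w$ is supported on matrices of rank at
least $m$. Then $\|\adj(\gamma-1)\|\gg T^m$. If $H(\gamma)\le B$ and
$H(\gamma^{\mathsf T})\le B$ both hold, then $\ct(\gamma)\gg T^{4\eta}$
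by~\eqref{eq:adjugate}, and such $\gamma$ are negligible by (iii). The two
contributions from (ii) can therefore be added. This gives the lower bound, with
$m/2-2\eta$ in place of $m/2$. It remains to let $\eta\to0$.
\end{proof}

\section{The leading constant}\label{sec:constant}

\begin{lemma}\label{lem:densities}
We have $c_{\mathrm{fin}}=1/\zeta_n$ and $\omega'=\omega$. The unit ball
$\mathbf B\subset M_n(\RR)$ satisfies
\[
  \nu_n(\mathbf B)=\frac{\pi^{n^2/2}}{\Gamma(\frac n2)\Gamma(\frac{nm}2+1)},\qquad
  \omega(\mathbf B)=
  \frac{\pi^{n^2/2}}{\Gamma(\frac n2)\Gamma(\frac m2)\Gamma(\frac{m^2}2+1)}.
\]
\end{lemma}

\begin{proof}
The fibers of $\tU\to\PP^m$ are isomorphic to $\mathbb A^m\times\SL_m$. Thus,
the factor of $c_{\mathrm{fin}}$ at $p$ is $\prod_{j=2}^n(1-p^{-j})$.

We parametrize a matrix $y$ of rank $m$ by its kernel and by its restriction to
the orthogonal complement of the kernel. At $y=(0\mid y')$, moving the kernel
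from $e_1$ to $e_1+v$ with $v\perp e_1$ changes the first column by $-y'v$, to
first order. The Jacobian with respect to the surface measure is therefore
$\det(y'^{\mathsf T}y')^{1/2}$. This is also the length of the gradient of
$\det$ at $y$. Hence,
\begin{equation}\label{eq:leray}
  \nu_n(w)=s_n\int_{\mathrm{O}(n)}\iint
  w\Bigl(r\blk0\beta zr^{-1}\Bigr)\dd\beta\dd z\dd r .
\end{equation}
In these coordinates, $\tr\adj y=\det z$, and dividing by its differential gives
$\omega=\omega'$.

By~\eqref{eq:leray}, $\nu_n(\mathbf B)$ is $s_n$ times the volume of the unit
ball in $\RR^{nm}$. Inserting~\eqref{eq:leray} for $\nu_m$ into the definition
of $\omega'$, we see that $\omega(\mathbf B)$ is $s_ns_m$ times the volume of
the unit ball in $\RR^{m^2}$.
\end{proof}

The measure $\omega$ is invariant under transposition. So
Theorem~\ref{thm:abstract} follows from Proposition~\ref{prop:count} and
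Lemma~\ref{lem:densities}.

\begin{proof}[Proof of Theorem~\ref{thm:concrete}]
The only possible rational eigenvalues are $\pm1$. Consider the unit polynomials
of degree $n$ with roots $O(T)$. Those with a factor of degree $a$ number
$O(T^{n(n-1)/2-a(n-a)})$, and $a(n-a)\ge n$ for $2\le a\le n-2$. Those divisible
by $t^2-1$ number $O(T^{n(n-1)/2-(2n-3)})$, and $2n-3\ge n$.
By~\eqref{eq:discard}, all these polynomials contribute
$O(T^{n^2-2n+\eps})=O(T^{m^2-1+\eps})$ to $N_n(T)$. Up to this error, $N_n(T)$
is the number of matrices with eigenvalue $1$ plus the number of those with
eigenvalue~$-1$.

Since $\omega$ is homogeneous, it gives no mass to the boundary of $\mathbf B$,
so Theorem~\ref{thm:abstract} applies to the indicator function of $\mathbf B$.
We use it with $e=1$ for the first number, and with $e=(-1)^n$ for the second
one, replacing $\gamma$ by $-\gamma$. Each number is asymptotic to
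$m\,\omega(\mathbf B)\zeta_n^{-1}T^{m^2}\log T$. This proves the first formula.
By~\eqref{eq:DRS}, the second one follows with
$C_n=2m\,\omega(\mathbf B)/\nu_n(\mathbf B)$.
\end{proof}

\end{document}
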